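\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\bk{\mathbf{k}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cS{\mathcal{S}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divi}{div}

\begin{document}

\title{Hypertranscendence and nonlinear difference equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Adamczewski, Dreyfus, and Hardouin proved that a series solving a linear shift, $q$-difference, or Mahler equation is either a (ramified) rational function or hypertranscendental. We study arbitrary algebraic equations $P(x,f,f\circ R,\dots,f\circ R^{\circ m})=0$, where $R$ is a rational map fixing the origin. We prove that every Puiseux series solution is algebraic or hypertranscendental if $R(x)=qx$ with $q$ transcendental, and also if $R$ has degree at least two and is not a power, Chebyshev, or Latt\`es map. The equation may be implicit, of any order and any degree. In the second case, the solution may even lie in an arbitrary field. For all other maps, apart from the shift, which we do not treat, the statement is false. The proof combines Willis's theory of totally disconnected groups with a finiteness theorem for the algebraic branch points of differential equations.
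\end{abstract}

\maketitle

\section{Introduction}

A function is \emph{differentially algebraic} if it satisfies a nonzero polynomial differential equation over $\C(x)$, and \emph{hypertranscendental} otherwise. Since H\"older's work on the Gamma function, the usual way to prove hypertranscendence has been to play a difference equation against a hypothetical differential equation. For linear difference equations, this approach led to a general theorem of Adamczewski, Dreyfus, and Hardouin \cite[Theorem 1.2]{ADH}. It concerns the operators $x\mapsto x+h$, $x\mapsto qx$ ($q$ not a root of unity), and $x\mapsto x^p$, and states that a series solution is hypertranscendental unless it lies in the field of coefficients.

Linearity cannot simply be dropped from this theorem. The exponential function and the modular invariant $J(x)=x^{-1}+744+\cdots$ are transcendental and differentially algebraic, and yet
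$$
\exp(2x)=\exp(x)^2\,,\qquad \Phi_p\big(J(x),J(x^p)\big)=0\,,
$$
where $\Phi_p$ is the modular polynomial. This raises the following question.

\medskip

\noindent\emph{For which operators is every solution of an algebraic difference equation either algebraic or hypertranscendental?}

\medskip

\noindent We answer it for the substitution by any rational map other than the shift.

\subsection{Statement of the main results}

Let $R\in\C(x)$ be nonconstant, with $R(0)=0$, and let $\C((x^{1/*}))$ be the field of Puiseux series, equipped with $\partial=d/dx$. Once a logarithm of the first nonzero coefficient of $R$ is chosen, $\rho(f)=f\circ R$ defines an automorphism of this field. We say that $f$ is \emph{$\rho$-algebraic} if
\begin{equation}\label{eq:main}
P\big(x,f,\rho (f),\dots,\rho^m(f)\big)=0
\end{equation}
for some $m\geq0$ and some nonzero $P\in\C[x,y_0,\dots,y_m]$. Allowing algebraic functions of $x$ as coefficients gives the same notion. We call $R$ \emph{exceptional} in the following two cases.
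\begin{itemize}
\item $\deg R=1$ and $R'(0)$ is an algebraic number.
\item $d=\deg R\geq2$ and $R$ is a Latt\`es map, or is conjugate by a M\"obius transformation to $x^{\pm d}$ or to $\pm T_d$, where $T_d(u+u^{-1})=u^d+u^{-d}$.
\end{itemize}
A Latt\`es map is a map such that $R\circ\Theta=\Theta\circ\Lambda$, where $\Lambda$ is a self-map of a curve of genus one and $\Theta$ is a nonconstant rational function on this curve; see \cite{Mi}.

\begin{theo}\label{thm:main}
Assume that $R$ is not exceptional, and let $f\in\C((x^{1/*}))$ satisfy an equation of the form \eqref{eq:main}. Then $f$ is either algebraic over $\C(x)$ or hypertranscendental.
\end{theo}

When $q$ is transcendental, this extends Case $\mathbf Q$ of \cite[Theorem 1.2]{ADH} from linear equations to all algebraic equations. Indeed, an algebraic solution of a linear $q$-difference equation is a ramified rational function, by \cite[Lemma 4.9]{ADH}. In general the word ``algebraic'' cannot be improved, as every algebraic function is $\rho$-algebraic. The next result shows that the assumption on $R$ is needed.

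\begin{propo}\label{prop:sharp}
Assume that $R$ is exceptional and is not of the form $x/(1+hx)$ with $h\in\C^*$. Then some transcendental $f\in\C((x))$ is both $\rho$-algebraic and differentially algebraic.
\end{propo}

In particular, the dichotomy fails for nonlinear equations in the Mahler case and for every algebraic $q$.

When $\deg R\geq2$, we need neither a fixed point nor a series expansion. Let us call \emph{$R$-field} any field extension $F$ of $\C(x)$ with an endomorphism $\rho$ extending $g\mapsto g\circ R$ and a derivation $\partial$ extending $d/dx$, such that
\begin{equation}\label{eq:chain}
\partial\circ\rho=R'(x)\,\rho\circ\partial\,.
\end{equation}
We write $F^\partial$ for the kernel of $\partial$. For instance, the meromorphic functions on a domain $V$ with $R(V)\subset V$ form an $R$-field with $F^\partial=\C$.

\begin{theo}\label{thm:abstract}
Let $R$ be a nonexceptional rational map of degree at least two, not necessarily fixing $0$, and let $F$ be an $R$-field. Every element of $F$ that is both $\rho$-algebraic and differentially algebraic over $\C(x)$ is algebraic over $F^\partial(x)$.
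\end{theo}

\begin{rem}
The map $x/(1+hx)$ is the shift in the variable $1/x$, and we prove nothing about it. We also do not classify the differentially algebraic solutions for exceptional maps.
\end{rem}

The earlier work closest to ours falls into three groups.
\begin{itemize}
\item Linear equations of any order. The proof in \cite{ADH} relies on the Galois theory of Hardouin and Singer \cite{HS}. It was extended to meromorphic solutions of shift equations by Dreyfus \cite{Dr}, and to elliptic coefficients by de Shalit, Hardouin, and Roques \cite{dSHR}.
\item Equations of order one attached to a general rational map. Ritt \cite{Ri} and Becker and Bergweiler \cite{BB} treated the equations of Schr\"oder, B\"ottcher, and Abel, where the same exceptional maps of degree at least two appear. Di Vizio, Fernandes, and Mishna \cite{DFM} studied $f\circ R=af+b$ when $R'(0)$ is zero or a root of unity.
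\item Special nonlinear equations. These include Poincar\'e's equation $f(qx)=S(f(x))$, with $S$ rational \cite{Ri} or, in part, algebraic \cite{DF}, and difference Riccati equations \cite{Ni}. Li and Scanlon \cite{LS} study which difference equations are consistent with a given differential equation that is minimal in the sense of model theory.
\end{itemize}

\subsection{Strategy of proof}

A solution of both a difference equation and a differential equation generates a field of finite transcendence degree. Geometrically, we obtain a variety with a foliation by curves, and an algebraic correspondence preserving this foliation. The main obstacle is that the correspondence is multivalued, so that each iteration may create new branch points on the leaves.

We show that these branch points disappear on a suitable variety (Proposition~\ref{prop:good}). We first prove that an algebraic differential equation of any order has only finitely many families of algebraic branch points with the maximal number of parameters. As a consequence, local monodromies have bounded orbits under conjugation by $\rho$. We then apply a theorem of Willis \cite{Wi}, whose relevance to difference fields was pointed out by Chatzidakis and Hrushovski \cite{CH}.

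If $\deg R\geq2$, a Wronskian estimate shows that the leaves are algebraic unless $R$ preserves an algebraic differential form up to a constant factor. This estimate is an elementary version of the algebraicity theorems of Bogomolov and McQuillan \cite{BM} and Bost \cite{Bo}. The underlying positivity of the cotangent bundle of a foliation was used by Favre and Pereira \cite{FP} for rational maps of surfaces. If $R(x)=qx$, we regard $q$ as a variable, continue the solutions at a place where $|q|>1$, and use the Borel--Dwork criterion \cite{Dw}. For linear $q$-difference equations, this last idea goes back to B\'ezivin and Boutabaa \cite{BeBo}.

\subsection{Two applications to iteration}

The first application concerns local conjugacies. It follows from Theorem~\ref{thm:main}, since the minimal polynomial of $S$ gives a relation between $f$ and $\rho(f)$.

\begin{coro}
Let $R$ be nonexceptional, with $R(0)=0$, and let $S\in x\C[[x]]$ be algebraic. Every $f\in x\C[[x]]$ such that $f\circ R=S\circ f$ is algebraic or hypertranscendental.
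\end{coro}

The second one is Theorem~\ref{thm:abstract} for the field of meromorphic functions on $\C$. From now on, $R_k$ denotes the $k$th iterate of $R$.

\begin{coro}
Let $R$ be a nonexceptional polynomial of degree at least two, and let $f$ be a transcendental meromorphic solution on $\C$ of an algebraic differential equation. Then the functions $f\circ R_k$, $k\geq0$, are algebraically independent over $\C(x)$.
\end{coro}

\subsection{Organization of the paper}

Section~\ref{sec:frame} introduces models and arcs. Section~\ref{sec:aux} contains the finiteness theorem for branch points and the construction of good models. Theorems~\ref{thm:main} and~\ref{thm:abstract} and Proposition~\ref{prop:sharp} are proved in Section~\ref{sec:proof}.

\section{The framework}\label{sec:frame}

In Sections~\ref{sec:frame} and~\ref{sec:aux}, $R$ is any nonconstant rational map.

\subsection{Models}

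The operators of an $R$-field $F$ extend to an algebraic closure $\overline F$. Relation \eqref{eq:chain} still holds there, by uniqueness of the extension of a derivation, and $\overline F^{\,\partial}$ is algebraic over $F^\partial$.

\begin{lem}\label{lem:L}
Let $f\in F$ be $\rho$-algebraic and differentially algebraic. Then $f$ belongs to an algebraically closed $R$-subfield $L$ of $\overline F$ of finite transcendence degree over $\C$, and $\rho$ is an automorphism of $L$.
\end{lem}

\begin{proof}
Let $L$ be the algebraic closure of $\C(x)(\partial^j\rho^if:i,j\geq0)$. By \eqref{eq:chain}, it is stable under $\rho$ and $\partial$, and every $\rho^if$ is differentially algebraic. If $m$ is minimal in \eqref{eq:main}, then $\rho^mf$ is algebraic over $\C(x,f,\dots,\rho^{m-1}f)$, and by induction so is every $\rho^if$. Hence $L$ has finite transcendence degree. Its subfield $\rho(L)$ is algebraically closed and has the same transcendence degree, so $\rho(L)=L$.
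\end{proof}

We fix such a field $L$, of transcendence degree $n$ over $\C$.

\begin{defi}
A \emph{model} is a $\partial$-stable subfield $K$ of $L$, finitely generated over $\C(x)$, such that $L/K$ is algebraic.
\end{defi}

A transcendence basis containing $x$, together with its first derivatives, generates a model. Every finite extension of a model is a model. A model is the fraction field of a finitely generated, normal, $\partial$-stable $\C$-algebra, which can be chosen to contain any given finite subset. Indeed, start with a finitely generated algebra and invert a suitable element.

\subsection{Valuations}

We write $\cO_w$ for the ring of a valuation $w$. A valuation of a model is \emph{divisorial} if it is discrete, trivial on $\C$, and its residue field has transcendence degree $n-1$ over $\C$.

\begin{lem}\label{lem:tame}
Let $E/K$ be a finite extension of fields of characteristic zero, $w$ a nontrivial real valuation of $E$ that is trivial on $\Q$, and $D$ a derivation of $K$, extended to $E$.
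\begin{itemize}
\item[(a)] If $w(Da)\geq w(a)$ for all $a\in K$, the same holds for all $a\in E$.
\item[(b)] If $w(E^*)=w(K^*)$ and $D$ preserves $\cO_w\cap K$, then $D$ preserves $\cO_w$.
\end{itemize}
\end{lem}

\begin{proof}
In both cases $D$ is continuous, so we may assume that the fields are complete. The extension is then tamely ramified. Let $E_0$ be its maximal unramified subextension. The valuation ring of $E_0$ is generated over that of $K$ by a root $y$ of a monic polynomial $H$ with integral coefficients such that $H'(y)$ is a unit. Differentiating $H(y)=0$ shows that $D$ preserves this ring. This proves (b), where $E=E_0$. It also proves (a) for $E_0$, since every element of $E_0^*$ is a unit times an element of $K^*$. Finally, $E$ has a basis over $E_0$ made of elements $z$ with $z^m\in E_0$ for some $m\geq 1$, whose values are distinct modulo $w(E_0^*)$. As $Dz/z=D(z^m)/(mz^m)$, assertion (a) follows.
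\end{proof}

\subsection{Arcs}

Let $\Omega$ be an algebraically closed field of transcendence degree $n-1$ over $\C$. Let $\cP=\Omega((t^{1/*}))$ be the field of Puiseux series over $\Omega$, where a prime denotes $d/dt$.

\begin{defi}
An \emph{arc} is a $\C$-embedding $\gamma:L\to\cP$ such that the valuation $w_\gamma=\ord_t\circ\gamma$ has residue field $\Omega$, $\gamma(x)'\neq0$, and
\begin{equation}\label{eq:arc}
\gamma(a)'=\gamma(x)'\,\gamma(\partial a)\qquad(a\in L)\,.
\end{equation}
\end{defi}

Thus an arc is a family of local solutions depending on $n-1$ parameters. The valuation $w_\gamma$ is nontrivial, since $L$ does not embed in $\Omega$ over $\C$. By the equality case of Abhyankar's inequality, its restriction to any model is divisorial.

Any element of $\cP$ of positive order can be taken as a new variable. This transforms arcs into arcs and multiplies $w_\gamma$ by a positive rational number. In this way every arc can be \emph{normalized}, which means that $\gamma(x)=x_0+t$ with $x_0\in\Omega$, or $\gamma(x)=1/t$. A normalized arc is \emph{ramified} on a model $K$ if $\gamma(K)\not\subset\Omega((t))$.

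\begin{lem}\label{lem:arcs}
Let $K$ be a model.
\begin{itemize}
\item[(a)] If $\gamma$ is an arc and $\sigma\in\Aut(L/\C)$ satisfies $\sigma^{-1}\partial\sigma\in L\partial$, then $\gamma\sigma$ is an arc. This applies to the group generated by $\rho$ and $\Gal(L/K)$.
\item[(b)] Let $\gamma$ be an arc and $s$ a uniformizer of $w_\gamma$ on $K$. Choose the variable so that $\gamma(s)=t$. Then $\gamma(K)\subset\Omega((t))$, and $(\partial s)^{-1}\partial$ preserves $\cO_{w_\gamma}\cap K$.
\item[(c)] Let $v$ be a divisorial valuation of $K$. If some $D\in K\partial$ preserves $\cO_v$ but not its maximal ideal, then every extension of $v$ to $L$ is proportional to $w_\gamma$ for some arc $\gamma$.
\end{itemize}
\end{lem}

\begin{proof}
(a) By \eqref{eq:arc}, $(\gamma\sigma(a))'=c\,\gamma\sigma(\partial a)$, where $c\neq0$ does not depend on $a$. Taking $a=x$ identifies $c$.

(b) The derivation $D=(\partial s)^{-1}\partial$ of $K$ satisfies $\gamma(Da)=\gamma(a)'$. Suppose that $\gamma(a)$, with $a\in K$, has a nonintegral exponent, and let $\mu$ be the least one. Applying to $a$ the operators $sD-i$, for all the exponents $i<\mu$ of $\gamma(a)$, we get an element of $K$ of value $\mu$. This is impossible, since $w_\gamma(K^*)=\Z$. Both assertions follow.

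(c) Let $\kappa$ be the residue field of $v$. The Taylor morphism $a\mapsto\sum_i\overline{D^ia}\,t^i/i!$ from $\cO_v$ to $\kappa[[t]]$ transforms $D$ into $d/dt$ and sends a uniformizer to a uniformizer. It therefore identifies the completion of $K$ with $\kappa((t))$. Every extension of $v$ to $L$ is induced by an extension $\gamma$ of this morphism to $L$, with values in $\overline\kappa((t^{1/*}))\simeq\cP$. The identity $\gamma(Da)=\gamma(a)'$ extends to $L$, so $\gamma$ is an arc.
\end{proof}

\section{Auxiliary results}\label{sec:aux}

\subsection{Finiteness of branch points}

The group $\Aut(\Omega/\C)$ acts on $\cP$ through the coefficients, and hence on arcs.

\begin{propo}\label{prop:finite}
Let $K$ be a model. The restrictions to $K$ of the normalized arcs that are ramified on $K$ form finitely many orbits under $\Aut(\Omega/\C)$.
\end{propo}

We deduce this from a statement about orders of vanishing. Let $A$ be a finitely generated $\C$-algebra with a $\C$-derivation $\partial$. Let $\gamma:A\to\cP$ be a $\C$-algebra morphism such that $\gamma(\partial a)=\gamma(a)'$. A \emph{$\gamma$-derivation} is a $\C$-linear map $\xi:A\to\cP$ with $\xi(ab)=\gamma(a)\xi(b)+\gamma(b)\xi(a)$. It is \emph{horizontal} if $\xi(\partial a)=\xi(a)'$ for all $a$. We call $\gamma$ \emph{split} if the $\cP$-vector space of $\gamma$-derivations has a horizontal basis. In other words, the variational equation along $\gamma$ has a full set of Puiseux solutions.

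\begin{lem}\label{lem:orders}
For every $a\in A$, the order of $\gamma(a)$ takes only finitely many values as $\gamma$ runs through the split morphisms.
\end{lem}

\begin{proof}
We discard the morphisms that vanish at $a$, and we invert $a$. Let $m$ be the number of generators in a presentation of $A$. Extend all maps to $A[t]$ by $\partial t=1$, $\gamma(t)=t$, and $\xi(t)=0$. Write $\theta$ both for $t\partial$ and for $t\,d/dt$. Set $u=\theta a/a$ and
$$
\omega_0(\xi)=\xi(a)/\gamma(a)\,,\qquad\omega_i(\xi)=\xi(\theta^{i-1}u)\quad(i\geq1)\,.
$$
If $\xi$ is horizontal, then $\omega_i(\xi)=\theta^i\omega_0(\xi)$.

Let $\gamma$ be split. The values of $\omega_0$ on a horizontal basis span an $\Omega$-vector space of dimension $p\leq m$. Choose a basis $y_1,\dots,y_p$ of this space with distinct orders $r_1,\dots,r_p$. Define operators by $\mathcal L_0=1$ and $\mathcal L_i=(\theta-\theta z_i/z_i)\mathcal L_{i-1}$, where $z_i=\mathcal L_{i-1}y_i$. By induction, $z_i$ has order $r_i$, and $\mathcal L_i$ has integral coefficients and reduces to $(\theta-r_1)\cdots(\theta-r_i)$. The operator $\mathcal L_p=\sum l_i\theta^i$ kills all the $y_i$, and its reduction has no multiple root. By linearity, we obtain integral elements $l_0,\dots,l_m$ of $\cP$ such that
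\begin{equation}\label{eq:simple}
\text{$l_0$ or $l_1$ is a unit, and }\ \sum_i l_i\,\omega_i(\xi)=0\ \text{ for every $\gamma$-derivation }\xi\,.
\end{equation}
The second condition says that a certain row vector is a linear combination of the rows of the Jacobian matrix of the presentation of $A$. It is therefore preserved by ultraproducts and by field extensions.

Suppose now that the orders of $\gamma_j(a)$ are pairwise distinct, for a sequence of split morphisms $\gamma_j$. Fix a nonprincipal ultrafilter on the indices and denote ultrapowers by a left star. The valued field ${}^*\cP$ is an immediate extension of its subfield generated by ${}^*\Omega$ and the monomials $t^\nu$, $\nu\in{}^*\Q$. In residue characteristic zero, a valued field has a unique maximal immediate extension up to isomorphism \cite{Ka}. Hence ${}^*\cP$ embeds, as a valued field over this subfield, in the Hahn field $\mathbb H$ with coefficients in ${}^*\Omega$ and exponents in ${}^*\Q$. The $\gamma_j$ thus give a ring morphism $\gamma:A[t]\to\mathbb H$ for which \eqref{eq:simple} holds, with $\mathbb H$ in place of $\cP$.

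The order $\mu$ of $\gamma(a)$ lies in ${}^*\Q\setminus\Q$. Viewed in ${}^*\Omega$, it is not in $\C$, so it is transcendental over $\C$. Modulo terms of positive order, we have $\gamma(u)\equiv\mu$ and $\gamma(\theta^iu)\equiv0$ for $i\geq1$, because the corresponding congruences hold for each $\gamma_j$. Choose a $\Q$-linear map $\lambda:{}^*\Q\to\Q$ with $\lambda(1)=0$ and $\lambda(\mu)=1$, and a $\C$-derivation $\mathrm d$ of ${}^*\Omega$ with $\mathrm d\mu=1$. The formulas
$$
D_1\Big(\sum c_\nu t^\nu\Big)=\sum\lambda(\nu)c_\nu t^\nu\,,\qquad D_2\Big(\sum c_\nu t^\nu\Big)=\sum \mathrm d(c_\nu)t^\nu
$$
define derivations of $\mathbb H$ that vanish on $\C[t]$ and do not decrease orders. For $\xi=D_1\gamma$, we have $\omega_0\equiv1$ and $\omega_i\equiv0$ for $i\geq1$. Hence $l_0\equiv0$. For $\xi=D_2\gamma$, the element $\omega_0$ is integral, $\omega_1\equiv1$, and $\omega_i\equiv0$ for $i\geq2$. Hence $l_1\equiv0$. This contradicts \eqref{eq:simple}.
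\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
We treat the arcs with $\gamma(x)=x_0+t$. For the others, replace $\partial$ by $-x^2\partial$. Let $A=\C[a_1,\dots,a_m]$ be a $\partial$-stable algebra with fraction field $K$, and let $\cS$ be the set of restrictions to $A$ of the arcs under consideration. It is stable under $\Aut(\Omega/\C)$ and under $I=\Gal(\cP/\Omega((t)))$.

Every $\gamma\in\cS$ is split. Indeed, let $s\in K$ be a uniformizer, and let $b_1,\dots,b_{n-1}\in K$ be units whose residues form a transcendence basis of $\Omega/\C$. Let $\mathrm d_1,\dots,\mathrm d_{n-1}$ be the corresponding partial derivations of $\Omega$, acting on coefficients. The $\gamma$-derivations $\gamma',\mathrm d_1\gamma,\dots,\mathrm d_{n-1}\gamma$ are horizontal. The matrix of values of $t\gamma',\mathrm d_1\gamma,\dots,\mathrm d_{n-1}\gamma$ on $ds/s,db_1,\dots,db_{n-1}$ is integral, with triangular invertible reduction. So these $n$ derivations form a basis. It follows that $\gamma_1\otimes\gamma_2:A\otimes_\C A\to\cP$ is also split, for all $\gamma_1,\gamma_2\in\cS$.

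By Lemma~\ref{lem:orders}, there is a finite set $\Sigma\subset\Q$ containing the orders of all the nonzero series $\gamma_1(a_i)-\gamma_2(a_i)$ with $\gamma_1,\gamma_2\in\cS$. Let $e$ be a common denominator of $\Sigma$. If $\tau\in I$ fixes $t^{1/e}$, then $\gamma(a_i)-\tau\gamma(a_i)$ has no exponent in $\frac1e\Z$, so it vanishes. Hence $\gamma(A)\subset\Omega((t^{1/e}))$ for all $\gamma\in\cS$. Moreover, since $\gamma$ is ramified, some $\gamma(a_i)-\tau\gamma(a_i)$ with $\tau\in I$ is nonzero. Therefore
\begin{equation}\label{eq:frac}
\text{some $\gamma(a_i)$ has an exponent in }\Sigma\setminus\Z\,.
\end{equation}

Let $c(\gamma)$ be the vector of coefficients of $t^\mu$, $\mu\in\Sigma$, in the series $\gamma(a_i)$. By the choice of $\Sigma$, it determines $\gamma$. Thus an automorphism of $\Omega/\C$ fixing $c(\gamma)$ fixes $\gamma$, and hence fixes the residue field of $K$. It follows that $\Omega$ is algebraic over $\C(c(\gamma))$. The locus $V_\gamma$ of $c(\gamma)$ over $\C$ is therefore an irreducible variety of dimension $n-1$, and it determines the orbit of $\gamma$.

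Suppose that $\gamma_1,\gamma_2,\dots\in\cS$ have pairwise distinct loci. For each nonzero $a\in A$, the orders of the $\gamma_j(a)$ are bounded, by Lemma~\ref{lem:orders}. Taking the ultraproduct coefficient by coefficient, we obtain an injective differential morphism $\gamma:A\to({}^*\Omega)((t^{1/e}))$ satisfying \eqref{eq:frac}. The locus of $c(\gamma)$ is irreducible and contains infinitely many $V_{\gamma_j}$, so its dimension is at least $n$. Hence there are $\C$-derivations $\mathrm d_1,\dots,\mathrm d_n$ of ${}^*\Omega$ such that the $\mathrm d_i\gamma$ are linearly independent over ${}^*\Omega$. As $\gamma$ is injective, the horizontal $\gamma$-derivations are the solutions of a linear differential system of rank $n$. Consequently $\gamma'=\sum\lambda_i\,\mathrm d_i\gamma$ with $\lambda_i\in{}^*\Omega$. Now let $\mu$ be the least nonintegral exponent of the series $\gamma(a_i)$ given by \eqref{eq:frac}. The monomial $t^{\mu-1}$ occurs in $\gamma(a_i)'$ but in none of the $\mathrm d_j\gamma(a_i)$, a contradiction.
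\end{proof}

\subsection{Tidy subgroups}

We use the following result of Willis \cite[Theorem 1]{Wi}, in the form recalled in \cite[\S2.1]{CH}.

\begin{theo}[Willis]\label{thm:willis}
Let $\alpha$ be an automorphism of a totally disconnected locally compact group $G$. There is a compact open subgroup $U$ of $G$ such that, with $U_\pm=\bigcap_{j\geq0}\alpha^{\pm j}(U)$, one has $U=U_+U_-$ and the group $U_{++}=\bigcup_{j\geq0}\alpha^j(U_+)$ is closed.
\end{theo}

Such a subgroup is called \emph{tidy}. The next property is also due to Willis.

\begin{lem}\label{lem:bounded}
Let $U$ be tidy and let $u\in U$. If $\{\alpha^k(u):k\geq0\}$ is relatively compact, then it is contained in $U$.
\end{lem}

\begin{proof}
Write $u=u_+u_-$ with $u_\pm\in U_\pm$. For $k\geq0$ we have $\alpha^k(u_-)\in U$, so the $\alpha^k(u_+)$ lie in a compact subset of $U_{++}$. The compact groups $\alpha^j(U_+)$ increase with $j$. By Baire's theorem, they are open in $U_{++}$ for large $j$. So one of them, say $\alpha^j(U_+)$, contains all the $\alpha^k(u_+)$. Then $\alpha^k(u_+)=\alpha^{-j}\alpha^{k+j}(u_+)\in U_+$.
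\end{proof}

\subsection{Good models}

\begin{propo}\label{prop:good}
There is a model $K$ such that, for every arc $\gamma$ and every $k\geq0$, the valuation $w_\gamma$ has the same value group on $K$ and on the compositum $K\cdot\rho^k(K)$.
\end{propo}

\begin{proof}
For $j\in\Z$, set $x_j=\rho^j(x)$ and $\partial_j=\rho^j\partial\rho^{-j}$. Let $G_j$ be the group of automorphisms of $L/\C(x_j)$ that commute with $\partial_j$. Since $x_{j+1}=R(x_j)$ and $\partial_{j+1}=R'(x_j)^{-1}\partial_j$, we have $G_j\subset G_{j+1}$. Give $G=\bigcup G_j$ the topology of pointwise convergence on the discrete set $L$. For every model $K'$, the profinite group $\Gal(L/K')$ is an open subgroup of $G$ contained in $G_0$, and these groups form a basis of neighbourhoods of the identity. So $G$ is totally disconnected and locally compact. The formula $\alpha(\sigma)=\rho^{-1}\sigma\rho$ defines an automorphism of $G$, and $\alpha(G_j)=G_{j-1}$.

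Let $U$ be a tidy subgroup. Being compact, it lies in some $G_j$. Replacing it by $\alpha^j(U)$, we may assume that $U\subset G_0$. Its fixed field $K$ contains $\C(x)$ and is stable under $\partial$. Since $U$ is compact, $L/K$ is Galois with group $U$. Since $U$ is open, $K$ is contained in a model. Hence $K$ is a model. Let $a$ be a finite tuple generating $K$ over $\C$.

Let $\gamma$ be an arc, with the variable chosen as in Lemma~\ref{lem:arcs}(b), and let $\tau\in\Gal(\cP/\Omega((t)))$. It suffices to prove that $\tau$ fixes $\gamma(\rho^k(K))$ for all $k\geq0$. As $\tau$ fixes $\gamma(K)$, there is $\iota\in U$ with $\tau\gamma=\gamma\iota$. Setting $\gamma_k=\gamma\rho^k$ and $\iota_k=\alpha^k(\iota)$, we have $\tau\gamma_k=\gamma_k\iota_k$. Thus the tuples $(a,\iota_k(a))$ and $(\gamma_k(a),\tau\gamma_k(a))$ have the same ideal $\mathfrak a_k$ of algebraic relations over $\C$.

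We claim that the ideals $\mathfrak a_k$, $k\geq0$, are finite in number. The automorphism $\tau$ fixes $\Omega$ and $\gamma_k(x)=R_k(\gamma(x))$. So it fixes the variable that normalizes the arc $\gamma_k$, and multiplies its roots by roots of unity. If this normalized arc is not ramified on $K$, then $\tau\gamma_k(a)=\gamma_k(a)$. Otherwise, Proposition~\ref{prop:finite} leaves finitely many possibilities for $(\gamma_k(a),\tau\gamma_k(a))$, up to $\Aut(\Omega/\C)$ and the change of variable. This proves the claim.

If $\mathfrak a_k=\mathfrak a_l$, then some element of $U$ sends $\iota_k(a)$ to $\iota_l(a)$, so that $\iota_l\in U\iota_kU$. Hence the $\iota_k$ lie in a compact set. By Lemma~\ref{lem:bounded}, they all lie in $U$. This means that $\iota$ fixes $\rho^k(K)$, as required.
\end{proof}

We call such a model \emph{good}.

\begin{coro}\label{cor:regular}
Let $K$ be a good model, $k\geq0$, and $w$ a divisorial valuation of $K\cdot\rho^k(K)$. If $D\in K\partial$ preserves $\cO_w\cap K$, then it preserves $\cO_w$.
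\end{coro}

\begin{proof}
If $D$ preserves the maximal ideal of $\cO_w\cap K$, Lemma~\ref{lem:tame}(a) applies. Otherwise $w$ comes from an arc, by Lemma~\ref{lem:arcs}(c), and Lemma~\ref{lem:tame}(b) applies.
\end{proof}

\section{Proofs of the main results}\label{sec:proof}

In Sections~\ref{sec:two} and~\ref{sec:one}, $f$ is $\rho$-algebraic and differentially algebraic, $L$ is given by Lemma~\ref{lem:L}, and $K$ is a good model.

\subsection{Maps of degree at least two}\label{sec:two}

Assume that $d=\deg R\geq2$. We write $\deg_c$ for the local degree of a map at a point $c$. Let $\cE\subset\mathbb P^1(\C)$ be the largest finite set such that $R^{-1}(\cE)=\cE$. Then
\begin{equation}\label{eq:localdeg}
\deg_cR_k=o(d^k)\qquad\text{for }c\notin\cE\,.
\end{equation}
Indeed, otherwise $R$ is totally ramified at $R_k(c)$ for all large $k$. There are at most two such points, so the orbit of $c$ ends in a cycle of totally ramified points. This cycle is its own preimage, whence $c\in\cE$.

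\subsubsection{An orbifold structure}

Let $C$ be the smooth projective curve whose function field is $K\cap\overline{\C(x)}$, and let $z_P$ denote a local parameter at a point $P$. A valuation, or an arc, is \emph{centered} at $P\in C$ if it induces a positive multiple of $\ord_P$ on $\C(C)$. The \emph{multiplicity} of an arc centered at $P$ is the integer $m(\gamma)=w_\gamma(z_P)/w_\gamma(s)$, where $s$ is a uniformizer of $K$. We set $\nu(P)=\infty$ if $x(P)\in\cE$ or if no arc is centered at $P$. Otherwise, $\nu(P)$ is the largest multiplicity of an arc centered at $P$. An arc of multiplicity greater than one is ramified once normalized. So, by Proposition~\ref{prop:finite}, this maximum exists, and it exceeds one for only finitely many $P$.

Complete $x$ into a transcendence basis $x,y_2,\dots,y_n$ of $K/\C$, and set $\bk_0=\C(y_2,\dots,y_n)$. Then $K/\bk_0$ is a function field in one variable. Its places are divisorial valuations, and every point of $C$ is the center of one of them. Let $A$ be a finitely generated, normal, $\partial$-stable algebra containing the $y_i$, with fraction field $K$. For all places $v$ outside a finite set $T$, the ring $\cO_v$ is a localization of $A$, so it is stable under $\partial$. If such a place is centered at $P$ and $c=x(P)$ is finite, then $\partial(x-c)=1$. Hence $x-c$ is a uniformizer of $v$, and Lemma~\ref{lem:arcs}(c) applies to $v$. In particular, $\nu(P)=1$ for all but finitely many $P$. We add to $T$ the places centered at the points where $x=\infty$ or $\nu\neq1$, and we define the $\Q$-divisor
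$$
\Delta=\divi(dx)+\sum_{P\in C}\Big(1-\frac1{\nu(P)}\Big)P\,.
$$

For $k\geq1$, let $C_k$ be the curve with function field $\C(C)\cdot\rho^k(\C(C))$. Let $\pi,\pi':C_k\to C$ correspond to the inclusion and to $\rho^k$. As $x\circ\pi'=R_k\circ x\circ\pi$, we have $\deg\pi'=d^k\deg\pi$. Set
$$
Z_k=\sum_{Q\in C_k}\Big(\frac{\deg_Q\pi'}{\nu(\pi'Q)}-\frac{\deg_Q\pi}{\nu(\pi Q)}\Big)Q\,.
$$
The coefficient of $Q$ in $\pi^*\Delta$ is $\ord_Q(dx)+1-\deg_Q\pi/\nu(\pi Q)$, and there is a similar formula for $\pi'$. Therefore
\begin{equation}\label{eq:Z}
Z_k=\pi^*\Delta-\pi'^*\Delta+\divi\big(R_k'(x)\big)\,,\qquad\frac{\deg Z_k}{\deg\pi}=-(d^k-1)\deg\Delta\,.
\end{equation}
If an arc $\gamma$ is centered at $Q\in C_k$, then $\gamma\rho^k$ is centered at $\pi'Q$. The value groups of $w_\gamma$ on $K$ and on $\rho^k(K)$ are then generated respectively by
\begin{equation}\label{eq:groups}
w_\gamma(z_Q)\frac{\deg_Q\pi}{m(\gamma)}\qquad\text{and}\qquad w_\gamma(z_Q)\frac{\deg_Q\pi'}{m(\gamma\rho^k)}\,.
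\end{equation}

\begin{lem}\label{lem:effective}
The divisor $Z_k$ is effective.
\end{lem}

\begin{proof}
Let $Q\in C_k$, $P=\pi Q$, and $P'=\pi'Q$. We may assume that $\nu(P)<\infty$. The group $\Gal(L/K)$ maps onto the absolute Galois group of $\C(C)$, which acts transitively on the valuations above $P$. So an arc centered at $P$ can be changed into an arc centered at $Q$ without changing its restriction to $K$. Composing with $\rho^k$ gives an arc centered at $P'$. Since $x(P')\notin\cE$, we get $\nu(P')<\infty$.

Let $\gamma_1$ be an arc centered at $P'$, of multiplicity $\nu(P')$. The same argument, applied to $\gamma_1\rho^{-k}$ and $\Gal(L/\rho^k(K))$, gives an arc $\gamma$ centered at $Q$ such that $\gamma\rho^k=\gamma_1$ on $K$. Since $K$ is good, the second number in \eqref{eq:groups} is an integer multiple of the first one. Hence
$$
\frac{\deg_Q\pi'}{\nu(P')}\geq\frac{\deg_Q\pi}{m(\gamma)}\geq\frac{\deg_Q\pi}{\nu(P)}\,,
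$$
as claimed.
\end{proof}

\subsubsection{A Wronskian estimate}

\begin{propo}\label{prop:wronskian}
If some $b\in K$ is transcendental over $L^\partial(x)$, then $\deg\Delta\geq0$.
\end{propo}

\begin{proof}
Fix $k\geq1$ and set $E=K\cdot\rho^k(K)$. We normalize each place $w$ of $E/\bk_0$ so that the value of a uniformizer is the degree of the place divided by $[E:K]$. Then $\sum_ww(a)=0$ for $a\in E^*$. Moreover, if $a\in K^*$ and $v$ is a place of $K$, the sum $\sum_{w\mid v}w(a)$ does not depend on $k$.

If $w$ is centered at $Q\in C_k$, let $w(Z_k)$ be $w(z_Q)$ times the coefficient of $Q$ in $Z_k$. If $w$ is trivial on $\C(C_k)$, set $w(Z_k)=0$. The sum of $w(z_Q)$ over the places centered at $Q$ is
$$
\frac{[E:\bk_0(C_k)]}{[E:K]}=\frac{[K:\bk_0(C)]}{\deg\pi}\,.
$$
Hence, by \eqref{eq:Z},
\begin{equation}\label{eq:total}
\sum_ww(Z_k)=-[K:\bk_0(C)]\,(d^k-1)\deg\Delta\,.
\end{equation}
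We shall show that the left-hand side is $o(d^k)$.

First let $w$ lie above $v\in T$. We have $w(Z_k)=0$, unless $v$ is centered above a point $c\notin\cE$ of the $x$-line. In that case, if $z_c\in\C(x)$ is a local parameter at $c$, then
$$
w(Z_k)\leq w(z_Q)\deg_Q\pi'\leq w(z_c)\deg_cR_k\,.
$$
By \eqref{eq:localdeg}, the places above $T$ contribute $o(d^k)$ to \eqref{eq:total}.

To bound the other terms, we choose $g_w\in E^*$, for every $w$, such that $D_w=g_w^{-1}\partial$ preserves either $\cO_w$ or $\cO_w\cap\rho^k(K)$. Let $v$ be the place of $K$ below $w$.
\begin{itemize}
\item If $v\in T$, we take $g_w=g_v$, where $g_v\in K^*$ is independent of $k$ and $g_v^{-1}\partial$ preserves $\cO_v$. Corollary~\ref{cor:regular} applies.
\item If $v\notin T$ and $w(Z_k)=0$, we take $g_w=1$. Corollary~\ref{cor:regular} applies again.
\item If $v\notin T$ and $w(Z_k)>0$, then $w$ is induced by an arc $\gamma$ centered at some $Q\in C_k$. Let $s\in K$ be a uniformizer for $\gamma\rho^k$, and take $g_w=\partial(\rho^ks)$. Then $D_w=\rho^k\circ\big((\partial s)^{-1}\partial\big)\circ\rho^{-k}$ preserves $\cO_w\cap\rho^k(K)$, by Lemma~\ref{lem:arcs}(b).
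\end{itemize}
In the third case, $\nu(\pi Q)=1$ and $x-c$ is a local parameter at $\pi Q$, where $c=x(Q)$. So \eqref{eq:arc} and \eqref{eq:groups} give
\begin{equation}\label{eq:gain}
w(g_w)=w(\rho^ks)-w(x-c)\geq w(Z_k)\,.
\end{equation}

Let $\varphi_1,\dots,\varphi_M$ be the $M=N^2$ elements $\rho^k(x^ib^j)$ with $0\leq i,j<N$. They are linearly independent over $L^\partial=\rho^k(L^\partial)$, so their Wronskian $W\in E$ with respect to $\partial$ is nonzero. Given $w$, let $\varphi$ be one of the $\varphi_i$ of least value. Then
$$
W=g_w^{\binom M2}\,\varphi^M\det\big(D_w^{\,j-1}(\varphi_i/\varphi)\big)_{1\leq i,j\leq M}\,,
$$
and the determinant lies in $\cO_w$. Summing over $w$, we find
$$
0=\sum_ww(W)\geq\binom M2\sum_ww(g_w)-hMN\,,
$$
where $h$ does not depend on $N$. Letting $N$ tend to infinity, we obtain $\sum_ww(g_w)\leq0$. By \eqref{eq:gain}, the places that do not lie above $T$ contribute at most $-\sum_{v\in T}\sum_{w\mid v}w(g_v)$ to \eqref{eq:total}. This bound does not depend on $k$. Hence \eqref{eq:total} is $o(d^k)$, which excludes $\deg\Delta<0$.
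\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abstract}]
Suppose that $f$ is transcendental over $F^\partial(x)$. Then $K$ is not algebraic over $L^\partial(x)$, so $\deg\Delta\geq0$. By \eqref{eq:Z} and Lemma~\ref{lem:effective}, we get $\deg\Delta=0$ and $Z_1=0$. Thus either $C$ has genus zero, or $C$ has genus one and $\Delta=\divi(dx)$. In both cases, $N\Delta=\divi(g)$ for some $N\geq1$ and $g\in\C(C)^*$. By \eqref{eq:Z}, the function $gR'(x)^N/\rho(g)$ is constant. So an $N$th root $h\in L$ of $g$ satisfies $\rho(h)=cR'(x)h$ with $c\in\C^*$.

The field $\C(x,h)$ is therefore stable under $\rho$. It defines a curve $\Gamma$ with a self-map $\Lambda$ of degree $d$ such that $x\circ\Lambda=R\circ x$, and the form $\eta=dx/h$ satisfies $\Lambda^*\eta=c^{-1}\eta$. By the Riemann--Hurwitz formula, $\Gamma$ has genus at most one. If the genus is one, $R$ is a Latt\`es map.

Assume that $\Gamma=\mathbb P^1$, and let $S$ be the set of zeros and poles of $\eta$. The formula
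$$
\ord_P\eta+1=\deg_P\Lambda\cdot(\ord_{\Lambda(P)}\eta+1)
$$
shows that $\Lambda^{-1}(S)\subset S$. As $S$ is finite, $\Lambda$ permutes $S$ and is totally ramified there. The same formula then shows that all the points of $S$ are simple poles, so there are two of them. In a suitable coordinate, $\Lambda(u)=u^{\pm d}$. The set $x^{-1}(\cE)$ is finite and is its own preimage under $\Lambda$, so it does not meet $\C^*$. Thus $R$ is a finite quotient of an affine map of a cylinder. Such a map is conjugate to $x^{\pm d}$ or $\pm T_d$, by \cite[Lemma 3.8]{Mi}. In all cases $R$ is exceptional, contrary to the assumption.
\end{proof}

\subsection{Maps of degree one}\label{sec:one}

Assume now that $\deg R=1$, that $q=R'(0)$ is transcendental, and that $L\subset\C((x^{1/*}))$. After conjugation by a M\"obius transformation fixing $0$, we have $R(x)=qx$. Set $\delta=x\partial$.

Choose an algebraically closed subfield $\bk_0$ of $\C$ such that $q\notin\bk_0$ and $\C$ is algebraic over $\bk_0(q)$. If $\bk$ is a finite extension of $\bk_0(q)$, the absolute values $|\cdot|_v=\exp(-\ord_v)$ attached to the places of $\bk/\bk_0$ satisfy the product formula. They are trivial on $\Q$.

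\subsubsection{The size of the coefficients}

\begin{lem}\label{lem:gcd}
Let $\chi,\psi\in\bk[Y]$ be nonzero, and assume that $\chi(m)\neq0$ for all integers $m>N$. Only finitely many places $v$ satisfy both $|\chi(m)|_v<1$ and $|\psi(q^m)|_v<1$ for some $m>N$.
\end{lem}

\begin{proof}
Taking norms, we find nonzero $\Phi,\Psi\in\bk_0[X,Y]$ such that $\chi$ divides $\Phi(q,Y)$ and $\psi$ divides $\Psi(q,Y)$ in $\bk[Y]$. We may assume that the coefficients of $\Phi$ with respect to $Y$ are coprime in $\bk_0[X]$. For all but finitely many $v$, the two inequalities imply that the residue $\xi\in\bk_0$ of $q$ satisfies
\begin{equation}\label{eq:common}
\Phi(\xi,m)=\Psi(\xi,\xi^m)=0\,.
\end{equation}
Each single $m>N$ accounts for finitely many places. So it suffices to show that \eqref{eq:common} has no solution when $m$ is large.

Consider the $\Q$-algebra generated by the nonzero coefficients of $\Phi$ and $\Psi$, their inverses, and the coefficients of a B\'ezout relation expressing the above coprimality. Map it to $\overline\Q$, and extend this map to a place of $\bk_0$ with values in $\overline\Q$, denoted by a bar. For large $m$, the leading coefficient of $\Phi(X,m)$ is a unit at this place. So a solution $\xi$ of \eqref{eq:common} has a finite image $\bar\xi$.

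Let $\mathrm h$ be the logarithmic Weil height. For a fixed $H\in\overline\Q[X,Y]$, the roots of $H(\bar\xi,Y)$ have height $O(\mathrm h(\bar\xi)+1)$, provided that this polynomial is nonzero. Now $\bar\Phi(\bar\xi,Y)$ is nonzero and vanishes at $m$. Hence $\mathrm h(\bar\xi)$ tends to infinity with $m$. In particular, $\bar\Psi(\bar\xi,Y)\neq0$ for large $m$. As this polynomial vanishes at $\bar\xi^m$, we get $m\,\mathrm h(\bar\xi)=O(\mathrm h(\bar\xi)+1)$, which is impossible for large $m$.
\end{proof}

Every element of $L$ is $\rho$-algebraic and differentially algebraic. It becomes a power series with the same two properties after multiplying it by a power of $x$ and replacing $(x,q)$ by $(x^{1/e},q^{1/e})$ for a suitable $e$. So the next lemma applies to all the elements of $L$. Its proof starts from a classical recurrence of Hurwitz; compare \cite{SS}.

\begin{lem}\label{lem:size}
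Let $b=\sum b_mx^m\in\C[[x]]$ be $\rho$-algebraic and differentially algebraic. Its coefficients lie in a finite extension $\bk$ of $\bk_0(q)$. Moreover, there are a finite set $S$ of places of $\bk/\bk_0$ and $\beta\geq1$ such that, for all $m$,
$$
|b_m|_v\leq\beta^{m+1}\quad(v\in S)\,,\qquad|b_m|_v\leq1\quad(v\notin S)\,.
$$
\end{lem}

\begin{proof}
Let $\theta$ be $\delta$ or $\rho$, so that $\theta x^m=\theta_mx^m$ with $\theta_m=m$ or $q^m$. Choose a nonzero polynomial $P_\theta(x,y_0,\dots,y_p)$ vanishing at $y_i=\theta^ib$, of least total degree in the $y_i$. Its partial derivatives with respect to the $y_i$ take values $P_i\in\C[[x]]$ that are not all zero. Let $\ell$ be the least order of the $P_i$, and let $\chi_\theta(Y)\neq0$ be the coefficient of $x^\ell$ in $\sum P_iY^i$. Write $b_{<m}=\sum_{j<m}b_jx^j$. For $m>\ell$, Taylor's formula gives
\begin{equation}\label{eq:rec}
\chi_\theta(\theta_m)\,b_m=-[x^{m+\ell}]\,P_\theta(x,b_{<m},\dots,\theta^pb_{<m})\,.
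\end{equation}
The right-hand side is a sum of terms $c\,b_{j_1}\cdots b_{j_r}$, with $r\leq\deg P_\theta$, $j_i<m$, and $\sum j_i\leq m+\ell$. Here $c$ is a coefficient of $-P_\theta$, multiplied by an integer if $\theta=\delta$ and by a power of $q$ if $\theta=\rho$.

Let $N$ exceed both values of $\ell$ and all the integer roots of $\chi_\delta$. Let $\bk$ be generated over $\bk_0(q)$ by $b_0,\dots,b_N$ and the coefficients of $P_\delta$ and $P_\rho$. By \eqref{eq:rec}, it contains all the $b_m$. At all but finitely many places, $q$ and these generators are integral and, by Lemma~\ref{lem:gcd}, one of $\chi_\delta(m)$ and $\chi_\rho(q^m)$ is a unit for each $m>N$. At such a place, all the $b_m$ are integral, by induction.

Now fix any place $v$, and take $\theta=\delta$. Distinct integers have distinct residues at $v$, so $|\chi_\delta(m)|_v$ is bounded away from zero for $m>N$. In each term of \eqref{eq:rec}, we have
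$$
\sum_i\max(0,j_i-N)\leq m-N-1\,.
$$
This is clear if at most one $j_i$ exceeds $N$. Otherwise the sum is at most $m+\ell-2N$. With $\beta_0=\max(1,|b_0|_v,\dots,|b_N|_v)$ and $\beta_1$ large enough, induction now gives $|b_m|_v\leq\beta_0\beta_1^{\max(0,m-N)}$.
\end{proof}

\subsubsection{Meromorphic continuation}

Fix an absolute value $|\cdot|$ on $\C$ that is trivial on $\bk_0$ and satisfies $|q|>1$. For $r>0$, let $\cH_r$ be the ring of Puiseux series $a=\sum a_\mu x^\mu$ such that $|a_\mu|r^\mu\to0$. The Gauss norm $\|a\|=\max|a_\mu|r^\mu$ is multiplicative on $\cH_r$.

\begin{propo}\label{prop:mero}
For every $r>0$, the good model $K$ is contained in the fraction field of $\cH_r$.
\end{propo}

\begin{proof}
Let $A$ be a finitely generated, normal, $\partial$-stable algebra containing $x$, with fraction field $K$. By Lemma~\ref{lem:size}, $A\subset\cH_r$ for some $r>0$. The Gauss norm extends to $K$, where $\|\delta a\|\leq\|a\|$. We extend it further to an absolute value of $L$. The same inequality holds there, by Lemma~\ref{lem:tame}(a).

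Let $k\geq0$, and let $B$ be the integral closure of $A$ in $E=K\cdot\rho^k(K)$. It is the intersection of its localizations at the primes of height one. Each of them is a divisorial valuation ring whose intersection with $K$ is a localization of $A$. By Corollary~\ref{cor:regular}, $B$ is stable under $\delta$.

We claim that $B\subset\cH_{r/2}$. Let $y=\sum y_\mu x^\mu\in B$, let $y^{(1)},\dots,y^{(p)}$ be its images under the $K$-embeddings of $E$ in $L$, and set $M=\max\|y^{(i)}\|$. Given $\mu\in\Q$, set $\mathcal D=\prod(\delta-\mu')$, where $\mu'$ runs through the exponents less than $\mu$ that occur in some $y^{(i)}$. The series $\mathcal Dy^{(i)}$ are the conjugates of $\mathcal Dy\in B$. So their $j$th elementary symmetric function $c_j$ lies in $A$, and $\|c_j\|\leq M^j$. Moreover, $\mathcal Dy^{(i)}=\lambda_ix^\mu+\cdots$, where $\lambda_i\in\C$ and the dots stand for terms of higher order. The $j$th elementary symmetric function of the $\lambda_i$ is the coefficient of $x^{j\mu}$ in $c_j$, so its absolute value is at most $(Mr^{-\mu})^j$. Hence $|\lambda_i|\leq Mr^{-\mu}$ for all $i$. One of the $\lambda_i$ is $y_\mu$ times a nonzero rational number. Thus $|y_\mu|\leq Mr^{-\mu}$, which proves the claim.

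It follows that $\rho^k(K)$ lies in the fraction field of $\cH_{r/2}$. Hence $K$ lies in that of $\cH_{|q|^kr/2}$, and $k$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\deg R\geq2$, apply Theorem~\ref{thm:abstract} to $F=\C((x^{1/*}))$, for which $F^\partial=\C$. If $\deg R=1$, it suffices to prove that every $b\in K$ is a ramified rational function, since $f$ is algebraic over $K$. After the change described before Lemma~\ref{lem:size}, $b$ is a power series satisfying the conclusion of that lemma, and it lies in the fraction field of every $\cH_r$. We follow the argument of Borel and Dwork \cite{Dw}. Set $H_l=\det(b_{i+j})_{0\leq i,j\leq l}\in\bk$. Then
\begin{equation}\label{eq:hankel}
|H_l|_v\leq\beta^{(l+1)^2}\quad(v\in S)\,,\qquad|H_l|_v\leq1\quad(v\notin S)\,.
\end{equation}

Let $r>1$ be a power of $|q|$, and write $ab=y$ with $a,y\in\cH_r$ and $a\neq0$. Keeping only one class of exponents modulo $\Z$, we may assume that $a$ and $y$ are power series and that $a(0)=1$. By the Weierstrass preparation theorem over the completion of $(\C,|\cdot|)$, there is a polynomial $Q$ with $Q(0)=1$ such that $Qb=\sum c_mx^m$ with $|c_m|=O(r^{-m})$. Column operations replace $b_{i+j}$ by $c_{i+j}$ in the columns of $H_l$ of index $j\geq\deg Q$. Hence
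$$
\log|H_l|\leq-\tfrac12\,l^2\log r+O_r(l)\,.
$$
On $\bk$, the absolute value $|\cdot|$ is a fixed positive power of some $|\cdot|_v$. If $r$ is large enough, the last bound, \eqref{eq:hankel}, and the product formula force $H_l=0$ for all large $l$. By Kronecker's criterion, $b$ is rational.
\end{proof}

\subsection{Exceptional maps}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
If $\deg R=1$, we may assume after conjugation that $R(x)=qx$, where $\sum n_iq^i=0$ for some integers $n_i$ that are not all zero. Then $f=\exp(x)$ satisfies $\prod\rho^i(f)^{n_i}=1$.

Assume that $\deg R\geq2$ and $0\notin\cE$, with $\cE$ as in Section~\ref{sec:two}. By \cite[\S3]{Mi}, there is a surjective map $\Theta:\C\to\mathbb P^1(\C)\setminus\cE$ with the following properties. It is an elliptic function or a rational function of $\exp(u)$, its fibers are the orbits of a group of Euclidean motions, and $R(\Theta(u))=\Theta(au+b)$ for some constants $a$ and $b$. After a translation, $\Theta(0)=0$. Then $\Theta(b)=0$, so, composing $au+b$ with one of the motions, we may assume that $b=0$. If the stabilizer of $0$ has order $e$, then $\Theta(u)=\Psi(u^e)$ for an invertible germ $\Psi$. The series $f=\Psi^{-1}$ satisfies $\rho(f)=a^ef$. Like $\Theta$, it is transcendental and differentially algebraic.

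Finally, assume that $0\in\cE$. Then $R$ becomes $z^d$ or $\pm T_d(z)$ in a M\"obius coordinate $z$ with $z(0)=\infty$. Define an algebraic series $u\in x\C[[x]]$ by $z=u^{-1}$ in the first case, and by $z=u+u^{-1}$ in the second one. Then $\rho(u)=\pm u^d$. The series $f=J(u^2)$ is transcendental and differentially algebraic, and it satisfies $\Phi_d(f,\rho(f))=0$.
\end{proof}

\end{document}
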